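\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\unskip\nobreak\hfill\mbox{ $\Box$}\par\medskip}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{proposition}[subsection]{Proposition}

\begin{document}

\title{Arithmetic A-hypergeometric monodromy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the monodromy group of a non-resonant A-hypergeometric system with rational parameters is an arithmetic group as soon as the A-polytope has dimension at least two and $A$ contains a small configuration which is independent of the parameters. For saturated $A$ this determines the monodromy group up to finite index, except for polytopes whose lattice width is bounded in terms of the dimension.
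\end{abstract}

\parindent=0pt
\parskip=3pt

\section{Introduction}

Since the work of Riemann and Schwarz on the Euler--Gauss equation, the basic problem about a hypergeometric system has been to find its monodromy group. We consider this problem for the A-hypergeometric systems of Gel'fand, Kapranov and Zelevinsky \cite{GKZ}, which include the equations of Appell, Lauricella and Horn.

Let $A=\{a_1,\ldots,a_N\}$ be a set of generators of $\Z^r$ on which some linear form $h$ takes the value $1$, and let $\alpha\in\Q^r$. The A-hypergeometric system for a function $\Phi(v_1,\ldots,v_N)$ consists of the equations
$$\prod_{l_i>0}\partial_i^{l_i}\Phi=\prod_{l_i<0}\partial_i^{-l_i}\Phi\qquad\Bigl(l\in\Z^N,\ \sum_il_ia_i=0\Bigr)$$
together with the vector equation $\sum_ia_iv_i\partial_i\Phi=\alpha\Phi$. The convex hull $Q(A)$ of $A$ is a polytope of dimension $d=r-1$. We call $\alpha$ {\it non-resonant} if $\alpha+\Z^r$ misses the boundary of the cone spanned by $A$. The following facts are proved in \cite{GKZ,Ad,B11}.

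\begin{theorem}\label{basic}
Let $\alpha$ be non-resonant. Then the rank of the system is the normalised volume of $Q(A)$. Its monodromy representation is irreducible and depends only on $\alpha$ modulo $\Z^r$.
\end{theorem}

One can ask three increasingly precise questions about the monodromy group. Is it finite? What is its Zariski closure? Is it an arithmetic group, that is, of finite index in the integral points of that closure?

For the one-variable functions $_nF_{n-1}$ the first two questions were settled by Beukers and Heckman \cite{BH}. The third has no uniform answer, since arithmetic groups \cite{SV} and groups of infinite index \cite{BT,FMS} both occur.

For general $A$, Beukers \cite{B10} answered the first question by a combinatorial criterion. Bod \cite{Bo1,Bo2} made it explicit for the classical families and for $d=2$. A method to compute monodromy matrices is given in \cite{B16}, and the Zariski closure for Lauricella's $F_C$ is studied in \cite{GK}.

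The third question is best understood for integrals over a line. Deligne and Mostow \cite{DM} found non-arithmetic groups among those of Lauricella's $F_D$. Venkataramana \cite{V14a,V14b} proved arithmeticity when the number of singular points is large compared with the denominator of the parameters. For hypersurfaces in projective space with constant coefficients, the monodromy group was found by Beauville \cite{Be} from the work of Ebeling \cite{Eb} and Janssen \cite{Ja}.

In this paper we answer the third question for all $A$ that satisfy the following condition.
\begin{itemize}
\item[$(*)$] We have $d\ge2$. There exist a point $p\in A$ and a basis $u_1,\ldots,u_d$ of the lattice $\Z^r\cap\ker h$ such that $p+u_j$, $p+3u_j$ and $p-3u_j$ belong to $A$ for $j=1,\ldots,d$.
\end{itemize}

Let $V$ be a vector space over a cyclotomic field $E$ with a non-degenerate hermitian form, or with a symmetric or alternating form if $E=\Q$. We write $\SU(V)$ for the group of isometries of determinant $1$, regarded as an algebraic group over $E\cap\R$. A group $\Gamma$ of isometries is called {\it arithmetic} if it stabilises an ${\cal O}_E$-lattice in $V$ and contains a subgroup of finite index in the stabiliser of that lattice in $\SU(V)$. The determinants of the elements of $\Gamma$ are roots of unity in $E$, so this describes $\Gamma$ up to finite index.

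\begin{theorem}\label{main}
Suppose that $A$ satisfies $(*)$ and that $\alpha\in\Q^r$ is non-resonant. Let $D$ be the common denominator of the coordinates of $\alpha$ and put $E=\Q(e^{2\pi i/D})$. Then the monodromy representation is defined on an $E$-vector space $V$ with a non-degenerate invariant form, and the monodromy group is arithmetic. The form is hermitian if $D>2$. If $D=2$ it is symmetric when $d+2h(\alpha)$ is odd and alternating otherwise.
\end{theorem}

In contrast to \cite{V14a,V14b}, the hypothesis on $A$ does not involve $D$. It also holds for all polytopes which are not too flat. Recall that the lattice width of a polytope is the minimal length of its image under a non-zero integral linear form.

\begin{corollary}\label{wide}
For every $d\ge2$ there is a number $w(d)$ with the following property. Suppose that $Q(A)$ has dimension $d$ and lattice width larger than $w(d)$, and that $A$ contains all lattice points of $Q(A)$. Then the monodromy group is arithmetic for every non-resonant $\alpha\in\Q^r$.
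\end{corollary}

The last hypothesis on $A$ follows from the saturation condition imposed in \cite{B10}. So in each dimension $d\ge2$, saturated systems with non-arithmetic monodromy are confined to polytopes of bounded width. Some exception is necessary, because the examples of Deligne and Mostow have width $1$. We do not decide which of the narrow polytopes give arithmetic groups, and we do not compute the index.

As an illustration take the seven points
$$(1,0,0),\quad(1,1,0),\quad(1,0,1),\quad(1,\pm3,0),\quad(1,0,\pm3).$$
The system has rank $36$. The parameter $\alpha=(\alpha_0,\alpha_1,\alpha_2)$ is non-resonant when none of the numbers $3\alpha_0\pm\alpha_1\pm\alpha_2$ is an integer. For every such $\alpha$ with $D>2$, the monodromy group is commensurable with a special unitary group of $36\times36$ matrices over $\Z[e^{2\pi i/D}]$. For $\alpha=(0,1/2,0)$ it is commensurable with ${\rm Sp}_{36}(\Z)$.

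Theorem \ref{main} is a consequence of Theorem \ref{geometric}, which also allows resonant parameters. In particular that theorem covers hypersurfaces in toric varieties. The method applies to cyclic covers as well. The Zariski closures of their monodromy groups were studied by Carlson and Toledo \cite{CT}.

\begin{theorem}\label{cyclic}
Let $Y$ be a smooth connected projective variety of dimension $d\ge2$, let $m\ge2$ and let $L$ be a line bundle on $Y$. Suppose that $L^m$ is very ample and that its sections generate the $8$-jets at some point. Consider the family of smooth cyclic covers $w^m=s$, where $s\in H^0(Y,L^m)$. In the eigenspace of $H_d$ for a primitive character of $\Z/m\Z$, let $V$ be the span of the vanishing cycles modulo its radical. Then the monodromy group acts on $V$ as an arithmetic group over $\Q(e^{2\pi i/m})$.
\end{theorem}

This includes cyclic covers of ${\mathbb P}^d$ branched along hypersurfaces of any degree at least $8$.

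Two ideas in the proof are borrowed. From \cite{Eb,Ja} we take the principle that one fixed diagram of vanishing cycles can force the whole group to be large. From \cite{V14a,SV} we take the strategy of proving arithmeticity by finding unipotent elements. In \cite{V14a} these elements come from a hermitian form which degenerates at special roots of unity, and this is why the bound there depends on $D$. Our starting point is a unipotent element which exists for all values of the parameters.

\section{A simple example}\label{example}

Let $E$ be a cyclotomic field, possibly $\Q$, and let $t\in E$ be a root of unity. Let $V$ be a finite-dimensional $E$-vector space with a non-degenerate form which is linear in the first variable and satisfies
$$\ip yx=t\,\overline{\ip xy}.$$
We call such a form $t$-hermitian. If $E\ne\Q$, a multiple of it is hermitian by Hilbert's Theorem 90. If $E=\Q$ it is symmetric or alternating.

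A {\it root} is a non-zero vector $\delta$ with $\ip\delta\delta=1+t$. The associated {\it reflection}
$$r_\delta(x)=x-\ip x\delta\,\delta$$
is an isometry. It sends $\delta$ to $-t\delta$ and does not change when $\delta$ is multiplied by a root of unity.

\begin{proposition}\label{star}
Let $c,a_1,a_2,b_1,b_2$ be roots. Suppose that the last four are mutually orthogonal and that $\ip{a_i}c=\ip{b_i}c=1$. Put
$$e=2c-t(a_1+a_2)-(b_1+b_2).$$
Then $\ip ee=\ip ec=0$. The group generated by the five reflections contains an element $u$ such that $u(x)=x+\ip xc\,e$ for all $x\in e^\perp$.
\end{proposition}

{\bf Proof}. Write $a=a_1+a_2$ and $b=b_1+b_2$. We have $\ip c{a_i}=\ip c{b_i}=t$ and $\ip ec=2(1+t)-2t-2=0$. Applying $r_{b_1}r_{b_2}$, then $r_c$ and then $r_{a_1}r_{a_2}$, we find
$$c\ \mapsto\ c-tb\ \mapsto\ t(c-b)\ \mapsto\ t(c-ta-b)=t(e-c).$$
Hence $e-c$ is a root, and $r_{e-c}$ is conjugate to $r_c$ in our group. From $\ip{e-c}{e-c}=\ip cc$ and $e\perp c$ we get $\ip ee=0$. For $x\in e^\perp$ we have
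$$r_{e-c}(x)=x+\ip xc(e-c)=r_c(x)+\ip xc\,e.$$
Since $r_c$ fixes $e$, we can take $u=r_c^{-1}r_{e-c}$.
\qed

When $t=1$ the five roots form the affine Dynkin diagram of type $D_4$. Then $e$ is the null root and $u$ is a translation. The Proposition says that this translation survives for every $t$.

\section{Unipotent elements}\label{unipotent}

We keep the notation of Section \ref{example}.

\begin{definition}
A {\rm reflection system} in $V$ consists of a group $\Gamma$ of isometries which stabilises an ${\cal O}_E$-lattice, and a set $\Delta$ of roots, such that
\begin{itemize}
\item[i)] $\Delta$ spans $V$, and $r_\delta\in\Gamma$ for all $\delta\in\Delta$;
\item[ii)] $\Delta$ is connected: it is not the union of two non-empty mutually orthogonal subsets.
\end{itemize}
\end{definition}

Fix a reflection system. Isotropic vectors are understood to be non-zero. For isotropic $e$, let $U_e$ be the group of isometries which fix $e$ and act trivially on $e^\perp/Ee$. It is the unipotent radical of the stabiliser of the line $Ee$ in $\SU(V)$. There is a surjective homomorphism $\theta:U_e\to e^\perp/Ee$, defined by
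$$g(x)=x+\ip x{\theta(g)}\,e\qquad(x\in e^\perp).$$
If $e^\perp\ne Ee$, its kernel is the commutator subgroup of $U_e$. For any $w\in V$ we have $g(w)-w\in e^\perp$. Expanding $\ip{g(w)}{g(x)}=\ip wx$ for $x\in e^\perp$ gives
\begin{equation}\label{eichler}
g(w)\equiv w-t^{-1}\ip we\,\theta(g)\pmod{Ee}.
\end{equation}

Let $W_e\subset e^\perp$ be the inverse image of the $\Q$-span of $\theta(\Gamma\cap U_e)$. A priori it is only a vector space over $\Q$. We have $W_{\lambda e}=\bar\lambda^{-1}W_e$ for $\lambda\in E^*$, and $\gamma W_e=W_{\gamma e}$ for $\gamma\in\Gamma$. Applying $1-r_\delta$ we obtain the rule
\begin{equation}\label{rule}
w\in W_e,\quad\delta\in\Delta\cap e^\perp\quad\Longrightarrow\quad\ip w\delta\,\delta\in W_e.
\end{equation}

We use the following theorem. It is due to Vaserstein, Tits, Raghunathan and Venkataramana; see \cite{Ra,V94}, and \cite{V14a} for this formulation. A more general result is proved in \cite{BM}.

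\begin{theorem}\label{generate}
Let $G$ be a connected absolutely almost simple group over a number field $K$, of $K$-rank at least $2$. Let $U$ and $U^-$ be the unipotent radicals of two opposite proper parabolic $K$-subgroups. A subgroup of $G({\cal O}_K)$ which meets $U({\cal O}_K)$ and $U^-({\cal O}_K)$ in subgroups of finite index has finite index in $G({\cal O}_K)$.
\end{theorem}

We call a non-degenerate subspace $V_0\subset V$ {\it large} if its Witt index is at least $2$ and, in case $t=1$, its dimension is at least $5$. Theorem \ref{generate} then applies to $\SU(V_0)$. We view this group as the subgroup of $\SU(V)$ which acts trivially on $V_0^\perp$.

\begin{proposition}\label{opposite}
Let $V_0$ be large, and let $e,e^*\in V_0$ be isotropic with $\ip e{e^*}\ne0$. Suppose that $e^\perp\cap V_0\subset W_e$ and $(e^*)^\perp\cap V_0\subset W_{e^*}$. Then $\Gamma$ contains an arithmetic subgroup of $\SU(V_0)$. In particular, $\varepsilon^\perp\cap V_0\subset W_\varepsilon$ for every isotropic $\varepsilon\in V_0$.
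\end{proposition}

{\bf Proof}. An element $g\in U_e$ with $\theta(g)\in V_0/Ee$ acts trivially on $V_0^\perp$. So the integral points of $U_e\cap\SU(V_0)$ which lie in $\Gamma$ span the abelianisation of this unipotent group over $\Q$. They therefore have finite index among all its integral points. The same holds for $e^*$. The stabilisers of $Ee$ and $Ee^*$ are opposite parabolic subgroups, so Theorem \ref{generate} applies. The last assertion follows because an arithmetic subgroup meets $U_\varepsilon\cap\SU(V_0)$ in an arithmetic subgroup.
\qed

\begin{proposition}\label{spread}
Under the hypotheses of Proposition \ref{opposite}, the group $\Gamma$ is arithmetic.
\end{proposition}

{\bf Proof}. For isotropic $\varepsilon\in V_0$ put
$$Y_\varepsilon=\{y\in V_0^\perp\ |\ Ey\subset W_\varepsilon\}.$$
This is an $E$-subspace, and it depends only on the line $E\varepsilon$. We first show that it does not depend on $\varepsilon$ at all. Since the Witt index of $V_0$ is at least $2$, any two isotropic vectors in $V_0$ are orthogonal to a third one. So it suffices to prove $Y_\varepsilon\subset Y_{\varepsilon'}$ when $\varepsilon,\varepsilon'$ are orthogonal and not proportional.

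Let $y\in Y_\varepsilon$. Choose $g\in\Gamma\cap U_\varepsilon$ with $\theta(g)=ny$ for some integer $n>0$. Then $g$ fixes $\varepsilon'$, so it preserves $W_{\varepsilon'}$. Choose $w\in V_0$ orthogonal to $\varepsilon'$ but not to $\varepsilon$. By Proposition \ref{opposite}, both $Ew$ and $E\varepsilon$ lie in $W_{\varepsilon'}$. Applying (\ref{eichler}) to all multiples of $w$, we find $Ey\subset W_{\varepsilon'}$. This proves the independence, and we write $Y=Y_\varepsilon$.

Next we show that every $\delta\in\Delta$ which is not orthogonal to $V_0\oplus Y$ lies in $V_0\oplus Y$. Write $\delta=\delta_0+y$ with $\delta_0\in V_0$ and $y\in V_0^\perp$.

If $\delta_0=0$, then $\delta$ is orthogonal to every $\varepsilon$ and pairs non-trivially with $Y$. Rule (\ref{rule}) gives $\delta\in Y$.

Suppose that $\delta_0\ne0$. A totally isotropic plane in $V_0$ contains a vector $\varepsilon$ which is orthogonal to $\delta_0$ and not proportional to it. Then there is $w\in\varepsilon^\perp\cap V_0$ with $\ip w\delta\ne0$. As $Ew\subset W_\varepsilon$, rule (\ref{rule}) gives $E\delta\subset W_\varepsilon$. Also $E\delta_0\subset W_\varepsilon$ by Proposition \ref{opposite}. Hence $y\in Y$.

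Since $\Delta$ is connected and spans $V$, it follows that $V_0\oplus Y=V$. Thus $W_e=e^\perp$ and $W_{e^*}=(e^*)^\perp$. We conclude by applying Proposition \ref{opposite} with $V$ in place of $V_0$.
\qed

\section{Grids}\label{grids}

Divide $\R^d$ into unit cubes with vertices in $\Z^d$. The faces of these cubes, of all dimensions, are called {\it cells}. Two distinct cells are {\it incident} if one is a face of the other.

\begin{definition}
A {\rm periodic grid} with multipliers $\chi_1,\ldots,\chi_d$ is a family of roots $\delta_\sigma$, indexed by the cells of $\R^d$, such that
\begin{itemize}
\item[i)] $\ip{\delta_\sigma}{\delta_\tau}=1$ if $\sigma$ is a proper face of $\tau$;
\item[ii)] $\ip{\delta_\sigma}{\delta_\tau}=0$ if the images of $\sigma,\tau$ in $(\R/3\Z)^d$ are distinct and not incident;
\item[iii)] translating $\sigma$ by $3$ in the $j$-th direction multiplies $\delta_\sigma$ by the root of unity $\chi_j$.
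\end{itemize}
A {\rm planar grid} is a family of roots $\delta_\sigma$, indexed by the cells of $[0,3]^2$, which satisfies i) and in which distinct non-incident cells have orthogonal roots.
\end{definition}

\begin{theorem}\label{criterion}
Let $(\Gamma,\Delta)$ be a reflection system. Suppose that one of the following holds.
\begin{itemize}
\item[a)] $\Delta$ contains a periodic grid with $d\ge2$, and $E=\Q(t,\chi_1,\ldots,\chi_d)$.
\item[b)] $\Delta$ contains a planar grid, and $E=\Q(t)$.
\end{itemize}
Then $\Gamma$ is arithmetic.
\end{theorem}

{\bf Proof}. We treat both cases together. We identify $\R^2$ with the plane of the first two coordinates in $\R^d$, and we consider the squares
$$C=[0,1]^2,\quad B=[1,2]\times[0,1],\quad C'=[2,3]^2,\quad B'=[1,2]\times[2,3].$$
Apply Proposition \ref{star} with $c=\delta_C$. For $a_1,a_2$ take the roots of the edges of $C$ through $(0,0)$, and for $b_1,b_2$ those of the edges through $(1,1)$. We get a vector $e$ with $\ip ee=0$. Since $B$ shares exactly one edge with $C$, we have $\ip e{\delta_B}=-1$, so $e\ne0$. The Proposition says that $\delta_C\in W_e$.

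Call a cell $\sigma$ {\it free} if $\delta_\sigma\perp e$. The following cells are free, where in case a) the conditions are read modulo $3$:
\begin{itemize}
\item vertices and edges which are not contained in $C$;
\item squares which have no edge in common with $C$;
\item the square $C$ itself;
\item the vertex $(1,1)$, because $\ip e{\delta_{(1,1)}}=2t-t-t=0$.
\end{itemize}
Suppose that $\sigma$ is free and $\lambda\delta_\sigma\in W_e$. Applying $r_{\delta_\sigma}$, we see that $\lambda t^k\delta_\sigma\in W_e$ for all $k\in\Z$. By (\ref{rule}) it follows that
\begin{equation}\label{step}
\lambda\delta_\tau\in W_e\quad\text{for every free cell $\tau$ incident with $\sigma$.}
\end{equation}

Let $o$ be the vertex $(2,2)$ and put $R=\{\lambda\in E\ |\ \lambda\delta_o\in W_e\}$. We can pass from $C$ to $(1,1)$, and then along edges via $(2,1)$ to $o$, using only free cells. Hence $1\in R$. Moreover, $R$ is a $\Q$-vector space which is stable under multiplication by $t$.

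In case a), every line through $o$ parallel to a coordinate axis consists of free cells, since one of its first two coordinates is constantly $2$. Following the $j$-th line over a distance $3$ and using (\ref{step}), we find that $R$ is stable under $\chi_j$. So $R=E$ in both cases.

The squares $C'$ and $B'$ are free and incident with $o$. The edges of $C'$ are free as well. By (\ref{step}), $W_e$ contains the $E$-span of the roots of these six cells. This span is orthogonal to $e$. It is also orthogonal to $\delta_B$, because $B$ has no edge in common with $C'$.

Let $e'$ be the vector which Proposition \ref{star} attaches to $C'$ and its edges. We have $\ip{e'}{e'}=0$ and $\ip{e'}{\delta_{B'}}\ne0$. So $H'=Ee'+E\delta_{B'}$ is a hyperbolic plane, and it is orthogonal to $\delta_{C'}$. Put $V_1=H'$ if $t\ne1$, and $V_1=H'\oplus E\delta_{C'}$ if $t=1$. Then $V_1$ is non-degenerate and contained in $W_e$. It is orthogonal to the hyperbolic plane $H=Ee+E\delta_B$. Hence $V_0=H\oplus V_1$ is large, and $e^\perp\cap V_0=Ee\oplus V_1\subset W_e$.

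Finally, let $e^*=r_{\delta_B}(e)=e+\delta_B$. Then $\ip e{e^*}=-1$. The reflection $r_{\delta_B}$ preserves $V_0$, so $(e^*)^\perp\cap V_0\subset W_{e^*}$. Now Proposition \ref{spread} applies.
\qed

\section{Proof of the main theorem}\label{proof}

Assume $(*)$. In the basis $p,u_1,\ldots,u_d$ of $\Z^r$ we write $a_i=(1,b_i)$ and $\alpha=(\alpha_0,\alpha_1,\ldots,\alpha_d)$. To $v\in\C^N$ we attach the Laurent polynomial
$$f_v(x)=\sum_{i=1}^Nv_ix^{b_i}$$
on $T=(\C^*)^d$, with zero set $Z_v$. Its monomials include $1$, $x_j$ and $x_j^{\pm3}$. The exponents of $1,x_1,\ldots,x_d$ are interior points of $Q(A)$. We put
$$E=\Q(e^{2\pi i/D}),\qquad t=(-1)^{d-1}e^{2\pi i\alpha_0}.$$

Let $\nabla\subset\C^N$ be the closure of the set of $v$ for which $Z_v$ is singular. Let $\nabla'$ be the closure of the set of $v$ for which the truncation of $f_v$ to some proper face of $Q(A)$ has a singular zero in $T$. This condition involves only the coefficients on the boundary of $Q(A)$. Over $U=\C^N\setminus(\nabla\cup\nabla')$ the pairs $(T,Z_v)$ form a locally trivial fibration, and the A-hypergeometric system has no singularities; see \cite{GKZ,GKZb}.

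Let ${\cal L}$ be the rank one local system over $E$ spanned by the branches of $f_v^{\alpha_0}x_1^{-\alpha_1}\cdots x_d^{-\alpha_d}$. When $\alpha_0\in\Z$ we omit the first factor, so that ${\cal L}$ is defined on all of $T$. Fix a base point $v\in U$ and put
$${\cal H}=\begin{cases}H_d(T\setminus Z_v,{\cal L})&\text{if }\alpha_0\notin\Z,\\ H_{d-1}(Z_v,{\cal L})&\text{if }\alpha_0\in\Z.\end{cases}$$
The group $\pi_1(U)$ acts on ${\cal H}$. It preserves the intersection form and the lattice given by homology with coefficients in ${\cal O}_E$.

Let ${\cal H}^{\rm van}$ be the span of the vanishing cycles along $\nabla$. Let $V$ be its quotient by the radical of the intersection form on ${\cal H}^{\rm van}$. We denote by $\Gamma$ the image of $\pi_1(U)$ in ${\rm GL}(V)$, and by $\Delta\subset V$ the set of images of the vanishing cycles.

\begin{theorem}\label{geometric}
If $A$ satisfies $(*)$, then $\Gamma$ is arithmetic for every $\alpha\in\Q^r$.
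\end{theorem}

{\bf Proof}. In Section \ref{cycles} we normalise the intersection form so that it is $t$-hermitian. We show there that $(\Gamma,\Delta)$ is a reflection system (Proposition \ref{connected}). We also show that $\Delta$ contains a periodic grid with multipliers $\chi_j=e^{-2\pi i\alpha_j}$ (Proposition \ref{torusgrid}). These multipliers together with $t$ generate $E$. So Theorem \ref{criterion} applies.
\qed

{\bf Proof} of Theorem \ref{main}. In Section \ref{euler} we show that for non-resonant $\alpha$ the monodromy representation of the A-hypergeometric system is $V\otimes_E\C$. Hence the Theorem follows from Theorem \ref{geometric}. If $D=2$, then $t=1$ exactly when $d+2\alpha_0$ is odd, and $\alpha_0=h(\alpha)$.
\qed

{\bf Proof} of Corollary \ref{wide}. We use the generalised flatness theorem of \cite{AHN}. It says that for every bounded set $X\subset\R^d$, each convex body of sufficiently large lattice width contains the image of $X$ under an affine automorphism of $\Z^d$. Take for $X$ the convex hull of the points $\pm3e_j$, where $e_1,\ldots,e_d$ is the standard basis. Then $(*)$ holds.
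\qed

\section{Vanishing cycles}\label{cycles}

Let ${\cal N}$ be the set of pairs $(v,x)$ such that $x$ is a singular point of $Z_v$. The equations of ${\cal N}$ can be solved for the coefficients of $1,x_1,\ldots,x_d$. Therefore
\begin{equation}\label{incidence}
{\cal N}\cong T\times\C^{N-d-1}.
\end{equation}
Ordinary double points occur, for instance for $\sum_j(x_j^3+x_j^{-3})-2d$. At such a point the projection ${\cal N}\to\C^N$ is an immersion. Its image has the tangent hyperplane $\sum_ix^{b_i}dv_i=0$, and this hyperplane determines $x$. It follows that $\nabla$ is an irreducible hypersurface, birational to ${\cal N}$. Its general point corresponds to a hypersurface with a single ordinary double point.

We need the following form of Picard--Lefschetz theory.

\begin{theorem}\label{PL}
After multiplication by a suitable constant, the intersection form on ${\cal H}$ is $t$-hermitian and has the following properties.
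\begin{itemize}
\item[a)] A path from the base point to a general point of $\nabla$ determines a vanishing cycle $\delta$, up to a root of unity in $E$. We have $\ip\delta\delta=1+t$, and the corresponding loop around $\nabla$ acts by $r_\delta$.
\item[b)] Let $\delta_1,\ldots,\delta_\mu$ belong to a distinguished system of paths in a pencil $f+s$, $s\in\C$. Then
$$\ip{\delta_i}{\delta_j}=S_{ij}+t\,\overline{S_{ji}},$$
where $S$ is the Seifert matrix of the system. This matrix is triangular with ones on the diagonal, and it does not depend on $\alpha_0$.
\item[c)] Let $f$ be a sum of functions in separate variables. Then the joins of the vanishing cycles of the summands form a distinguished system for $f$. Its Seifert matrix is the tensor product of the Seifert matrices of the summands.
\end{itemize}
\end{theorem}

For $\alpha_0\in\Z$, parts a) and b) are classical; see \cite[Chapter 2]{AGV}. For $\alpha_0\notin\Z$ they are the twisted formulas of Givental \cite{Gi}. These also follow from the results of Pham \cite{Ph} and part c), applied to the hypersurface $w^D=f(x)$, whose homology has ${\cal H}$ as an eigenspace. Part c) is the theorem of Sebastiani--Thom and Gabrielov \cite{Ga,AGV}. The proofs take place near the Lefschetz thimbles, so they are not affected by the coefficient system $\prod_jx_j^{-\alpha_j}$.

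\begin{proposition}\label{torusgrid}
The set $\Delta$ contains a periodic grid with multipliers $e^{-2\pi i\alpha_j}$.
\end{proposition}

{\bf Proof}. Consider first $g(x)=x^3+x^{-3}$. Its six critical points lie on the unit circle, where they are alternately minima and maxima, with values $-2$ and $2$. Identify the circle with $\R/3\Z$ in such a way that the minima are the vertices and the maxima are the midpoints of the edges.

Join the regular value $0$ to $\pm2$ by real segments. The thimbles are the six arcs into which the zeros of $g$ cut the circle. Two distinct vanishing cycles meet only if their arcs are adjacent, and then they meet in one point. Orient the arcs alternately. Choose the branches of $x^{-\alpha_j}$ on them by lifting the arcs to $\R$.

The thimbles are now indexed by the cells of $\R$, and translation by $3$ multiplies them by $e^{-2\pi i\alpha_j}$. The Seifert pairing of the thimbles of $\sigma$ and $\tau$ is $1$ if $\sigma$ is a face of $\tau$. It is $0$ if this does not hold modulo $3$. (With the opposite convention for Seifert matrices one exchanges minima and maxima.)

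Now take
$$f=\sum_{j=1}^d\epsilon_j\,g(x_j),\qquad\epsilon_1\gg\cdots\gg\epsilon_d>0.$$
By Theorem \ref{PL} c) the pencil $f+s$ has a distinguished system indexed by the cells of $\R^d$ modulo $3$. A product of cells is a face of another such product exactly when this holds in each factor. So the Seifert pairing has the same description as before. By Theorem \ref{PL} b) the vanishing cycles satisfy the conditions for a periodic grid.

It remains to replace $f$ by a nearby general $f_v$. The line $f_v+s$ then misses $\nabla'$ and meets $\nabla$ transversally in general points. The thimbles are compact. They therefore deform to thimbles of the new pencil with the same intersection numbers.
\qed

\begin{proposition}\label{connected}
The pair $(\Gamma,\Delta)$ is a reflection system.
\end{proposition}

{\bf Proof}. Since $\nabla$ is irreducible, $\Gamma$ permutes the vanishing cycles transitively, up to roots of unity. By Proposition \ref{torusgrid}, each of them therefore pairs non-trivially with another one. So the elements of $\Delta$ are non-zero. By Theorem \ref{PL} they are roots whose reflections lie in $\Gamma$. It remains to prove that $\Delta$ is connected.

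Join two elements of $\Delta$ if they are not orthogonal. Then $\Gamma$ permutes the components of this graph transitively. A reflection $r_\delta$ fixes the components which do not contain $\delta$, and hence it fixes all components. So the action of $\pi_1(U)$ on the components factors through $\pi_1(U')$, where $U'=\C^N\setminus\nabla'$.

Let $\nabla^\circ\subset\nabla\cap U'$ be the open set of general points. A loop in $\nabla^\circ$ can be pushed off to a nearby loop in $U$. Along this loop the vanishing cycle returns to a multiple of itself. Thus the image of $\pi_1(\nabla^\circ)$ in $\pi_1(U')$ stabilises a component, and it suffices to show that this image is all of $\pi_1(U')$.

We have $U'={\cal B}\times\C^k$. Here ${\cal B}$ is open in the space of boundary coefficients, and $k$ is the number of interior points in $A$. The coefficients eliminated in (\ref{incidence}) belong to interior points. So the part of ${\cal N}$ over $U'$ is ${\cal B}\times T\times\C^{k-d-1}$, and $\nabla^\circ$ is isomorphic to a dense Zariski open subset of it. Hence $\pi_1(\nabla^\circ)$ maps onto $\pi_1({\cal B})=\pi_1(U')$.
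\qed

{\bf Proof} of Theorem \ref{cyclic}. Here $E=\Q(e^{2\pi i/m})$, and $t$ is $(-1)^{d-1}$ times a primitive $m$-th root of unity. Thus $E=\Q(t)$. Theorem \ref{PL} holds for the eigenspace under consideration, with the same references.

The singular sections form an irreducible hypersurface in $H^0(Y,L^m)$, whose general member has a single ordinary double point. The fundamental group of the complement is generated by conjugate loops around this hypersurface. So $\Gamma$ is generated by the reflections in the vanishing cycles, and it permutes these cycles transitively up to roots of unity. As above, the reflections fix each component of $\Delta$. Hence $\Delta$ is connected once it contains two non-orthogonal roots. It now suffices to find a planar grid.

Let $P$ be the Chebyshev polynomial of degree $8$. Its seven critical points are real, and they are alternately minima and maxima. They correspond to the seven cells of $[0,3]$. Put
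$$g=P(x_1)+\epsilon P(x_2)+x_3^2+\cdots+x_d^2$$
with $\epsilon>0$ small. The argument of Proposition \ref{torusgrid} shows that the vanishing cycles of $g+s$ form a planar grid. (With the opposite convention for Seifert matrices one uses $-P$.)

Choose local coordinates and a trivialisation of $L$ at the point where the $8$-jets are generated. Choose also a linear right inverse of the jet map. It provides sections $\sigma_{\rho,s}$ with $8$-jet $\rho^8(g(x/\rho)+s)$. As $\rho\to0$ we have $\rho^{-8}\sigma_{\rho,s}(\rho x)\to g(x)+s$, uniformly on compact sets. So for small $\rho$, after a general perturbation, the thimbles of $g$ give vanishing cycles of our family with the same intersection numbers. Now Theorem \ref{criterion} b) applies.
\qed

\section{Euler integrals}\label{euler}

We return to the notation of Section \ref{proof} and identify $V$ with the space of solutions.

\begin{proposition}
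If $\alpha$ is non-resonant, then the monodromy representation of the A-hypergeometric system is isomorphic to $V\otimes_E\C$.
\end{proposition}

{\bf Proof}. By Theorem \ref{basic} we may change $\alpha_0$ by an integer. We arrange that $\alpha_0>0$ if $\alpha_0\notin\Z$, and that $\alpha_0=-1$ otherwise. For $\gamma\in{\cal H}$ put
$$I(\gamma)=\int_\gamma f_v(x)^{\alpha_0}\,x_1^{-\alpha_1}\cdots x_d^{-\alpha_d}\ \frac{dx_1}{x_1}\wedge\cdots\wedge\frac{dx_d}{x_d}.$$
When $\alpha_0=-1$ the integral is taken over the tube around $\gamma$. Differentiation under the integral sign gives the equations attached to the relations among the $a_i$. The homogeneity of $f_v$ in $v$ and the substitutions $x_j\mapsto\lambda x_j$ give the remaining equations. So $I$ is a linear map from ${\cal H}^{\rm van}\otimes\C$ to the solution space, and it commutes with monodromy.

Let $\delta$ be a vanishing cycle, and let $s$ be the critical value of $f_v$ which tends to $0$ at the end of the corresponding path. By the Morse lemma, $I(\delta)$ is asymptotic to a non-zero constant times $s^{\alpha_0+d/2}$. Hence $I(\delta)\ne0$. Since the solution space is irreducible, $I$ is surjective.

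Suppose that $I(\gamma)=0$. For every vanishing cycle $\delta$ we have
$$0=I(\gamma)-I(r_\delta\gamma)=\ip\gamma\delta\,I(\delta).$$
So the kernel of $I$ is contained in the radical of ${\cal H}^{\rm van}\otimes\C$. The radical is a proper invariant subspace by Proposition \ref{torusgrid}. Its image under $I$ is therefore a proper invariant subspace of the solution space, and so it is zero. Thus the kernel of $I$ equals the radical.
\qed

\end{document}
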